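\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{AssumptionA}{Assumption A}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LWE}{\mathrm{LWE}}

\title{Hardness of Estimating Convex Polytopes \\ with Few Vertices from Uniform Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A polytope of $\R^d$ with polynomially many vertices can be estimated from polynomially many of its points, drawn uniformly. The polytope learning problem asks whether this can be done in polynomial time, as it can for simplices. We show that it cannot, unless the length of the shortest vector of every lattice can be approximated within a polynomial factor in randomized polynomial time. This holds for polytopes with $d+d^{\eta}$ vertices, for any $\eta>0$, and for estimators that may return sets of any shape. The worst-case risk of an efficient estimator cannot be bounded away from that of the empty set. Under the subexponential hardness of learning with errors, the time needed is exponential in a power of $d$, and polylogarithmically many vertices beyond those of a simplex already rule out polynomial time. The proof approximates a body with exponentially many independent layers by a polytope with few vertices, up to an exponentially small volume.
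\end{abstract}

\section{Introduction}

\subsection{Definitions and notations}

Let $d\geq 2$, and let $P$ be an unknown polytope of $\R^d$. The data are independent random points
\begin{equation}\label{model}
X_1,\ldots,X_n, \quad\text{each uniformly distributed on } P.
\end{equation}
We write $\PP_P$ and $\E_P$ for the corresponding probability and expectation, and $|G|$ for the Lebesgue measure of a set $G$. Our interest is in large values of $d$.

For $r\geq d+1$, let $\mathcal P_{d,r}$ be the class of polytopes contained in $[-1,1]^d$, with at most $r$ vertices and with volume at least $1/d!$, the volume of the standard simplex. This normalization makes it meaningful to handle the data with polynomially many digits. The risk of an estimator $\hat G\subseteq[-1,1]^d$ is
\begin{equation*}
\mathcal R_n(\hat G;\mathcal P_{d,r})=\sup_{P\in\mathcal P_{d,r}}\E_P\left[\min\left(1,\frac{|\hat G\triangle P|}{|P|}\right)\right].
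\end{equation*}
The empty set has risk $1$.

We say that $\hat G$ has \emph{cost} $T$, where $T\geq n$, if it is computed by a randomized program whose length and running time on a fixed universal Turing machine are at most $T$. The program reads the first $T$ binary digits of the coordinates of the data. It prints a Boolean circuit which decides, from the first $T$ digits of the coordinates of a point, whether this point is in $\hat G$. A \emph{polynomial-time estimator} is a single program whose cost is polynomial in $d$. The set $\hat G$ need not be convex. Procedures that return a list of rational vertices are covered: linear programming converts the list into a circuit, with a polynomial increase of the cost and a negligible change of the risk.

Throughout, $\|\cdot\|_1$ is the $\ell_1$ norm and $t_+=\max(t,0)$. The sign of $0$ is $+1$. The constants in $O(\cdot)$ are absolute.

\subsection{Former results and contributions}

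The algorithmic study of model \eqref{model} began with Frieze, Jerrum and Kannan \cite{FJK}, who learned parallelepipeds in polynomial time and asked about other bodies. Anderson, Goyal and Rademacher \cite{AGR} did the same for simplices. General convex bodies require too many observations: $2^{\Omega(\sqrt d)}$ by Goyal and Rademacher \cite{GR}, and $2^{\Omega(d)}$ by Kur, Dagan and Rakhlin \cite{KDR}.

For polytopes with polynomially many vertices this statistical obstacle disappears. The lack of an efficient algorithm for them is pointed out in \cite{AGR}, and Goyal \cite{Goyal} poses the question under the name of the \emph{polytope learning problem}. The analogous question for facets is stated in \cite{GR}; we do not settle that one.

To our knowledge, no computational lower bound was available for the polytope learning problem. Finding a smallest enclosing simplex is NP-hard \cite{Packer}, but simplices are easy to learn, so results of this type do not apply to random data. Intersections of halfspaces are hard to learn under lattice assumptions \cite{KS,Tiegel}, but there the reduction chooses the law of the examples. In model \eqref{model} the polytope determines the law, and this law is log-concave. On the positive side, vertices can be recovered from exact moments of high order \cite{GLPR} or, under a separation condition, from an approximate optimization oracle \cite{BKK}.

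A related paper is that of Brunel \cite{Brunel}, which treats a regression model in fixed dimension and does not consider running time. Its central idea is that an estimator designed for polytopes with few vertices also handles any set that is close in volume to such a polytope. For the lower bound on convex sets, it uses a fixed body carrying many small caps that can be switched independently. Our construction resembles both ideas. We build a body with $2^N$ layers whose thicknesses are the values of a function that is hard to learn. We then show that a polytope with $N^{O(1)}$ vertices is so close to this body that a sample of subexponential size cannot tell them apart. The general approximation bound used in \cite{Brunel} would require exponentially many vertices, and the main new step is a bound that avoids this (Theorem \ref{thm:approx}).

Several ingredients are borrowed. Goyal and Rademacher \cite{GR} placed peaks on the facets of a cross-polytope and amplified distances by products. Klivans and Sherstov \cite{KS} expressed closeness to an integer through quadratic inequalities. Daniely and Vardi \cite{DV} encoded bits in continuous inputs and masked the region where a bit changes. The final argument is a pseudoentropy argument in the sense of \cite{HILL}.

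Section 2 contains a statistical upper bound and the computational lower bound. Section 3 describes the approximation result. Section 4 is a discussion, and the proofs are in Sections 5 and 6.

\section{Estimation of Polytopes with Few Vertices}

\subsection{Upper bound}

We first record that few observations are enough. Let $H=4^d\,d!\,n^2$, and consider the convex hulls of at most $r$ points of $[-1,1]^d\cap H^{-1}\Z^d$. Let $\hat P$ be one of smallest volume among those that contain the sample, and let $\hat P=\emptyset$ if none does.

\begin{theorem}\label{thm:upper}
For all $d\geq2$, $r\geq d+1$ and $n\geq 1$,
\begin{equation*}
\mathcal R_n(\hat P;\mathcal P_{d,r})=O\left(\frac{dr\,(d\ln d+\ln n)}{n}\right).
\end{equation*}
\end{theorem}

This is the discretization argument of \cite{Brunel,Brunel2} with the dimension made explicit, and we claim no novelty for it. It shows that the obstacle described next is purely computational.

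\subsection{Lower bound}

We use the learning with errors problem of Regev \cite{Regev}.

\begin{definition}
Let $k\geq3$, $q=2^k$ and $\alpha\in(0,1)$. In the problem $\LWE(k,\alpha)$, one may request independent pairs $(A,b)\in\Z_q^k\times\Z_q$, with $A$ uniform, and one must decide between two hypotheses.
\begin{itemize}
\item Under the null hypothesis, $b$ is uniform and independent of $A$.
\item Under the alternative, $b=\langle A,s\r+e \bmod q$. Here $s$ is drawn once, uniformly in $\Z_q^k$. For each pair, $e$ is the integer nearest to an independent centered Gaussian variable with standard deviation $\alpha q/\sqrt{2\pi}$.
\end{itemize}
A test solves the problem if it errs with probability at most $1/10$ under each hypothesis.
\end{definition}

\begin{theorem}\label{thm:lower}
There is an absolute constant $k_0$ with the following property. Let $k\geq k_0$, $d\geq k^{30}$ and $2^{-k}\leq\alpha\leq k^{-30}/n$. Suppose that an estimator $\hat G$ of cost $T$, based on $n$ observations, satisfies
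\begin{equation}\label{weak}
\PP_P\left[|\hat G\cap P|\geq\frac{|P|}{k}\ \text{ and }\ |\hat G|\leq 2^k|P|\right]\geq\frac1k,\quad\forall P\in\mathcal P_{d,\,d+k^{30}}.
\end{equation}
Then $\LWE(k,\alpha)$ is solved, in time $(Td)^{O(1)}$, by a test that uses $\hat G$ as a subroutine.
\end{theorem}

Condition \eqref{weak} is much weaker than a small risk. It only asks for a set that covers a small part of $P$, and the volume of that set may be exponentially too large.

Recall the problem $\mathrm{GapSVP}_\lambda$. Given a basis of a $k$-dimensional lattice and a number $\ell$, one must decide whether the shortest nonzero vector has length at most $\ell$ or more than $\lambda\ell$. We use the following known result, due to Peikert \cite{Peikert} and to Micciancio and Peikert \cite{MP}; see also \cite[Section 2]{BLPRS}. If $\alpha=k^{-c}$ for a constant $c>0$ and $\LWE(k,\alpha)$ is solved in polynomial time, then $\mathrm{GapSVP}_\lambda$ has a classical randomized polynomial-time algorithm, valid for every lattice, with $\lambda=(k/\alpha)(\ln k)^{O(1)}$. No polynomial-time algorithm is known for any polynomial $\lambda$.

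\begin{corollary}\label{cor:poly}
Let $\eta>0$ and $\varepsilon<1$. Suppose that a polynomial-time estimator has risk at most $\varepsilon$ on $\mathcal P_{d,\,d+\lfloor d^{\eta}\rfloor}$ for all large $d$. Then, for some constant $c$, $\mathrm{GapSVP}_{k^c}$ is solvable in randomized polynomial time.
\end{corollary}

This answers the polytope learning problem in the negative, under the basic assumption of lattice cryptography. A quantitative statement follows from the usual subexponential form of that assumption.

\begin{AssumptionA}
There exists $\delta\in(0,1)$ such that, for all large $k$, no randomized circuit of size $2^{k^\delta}$ solves $\LWE(k,2^{-k^\delta})$.
\end{AssumptionA}

\begin{corollary}\label{cor:exp}
Under Assumption A, there are positive constants $c_1$ and $c_2$, depending only on $\delta$, such that the following holds for every $\varepsilon<1$ and all large $d$. If $(\ln d)^{c_1}\leq j\leq d$, then every estimator with risk at most $\varepsilon$ on $\mathcal P_{d,d+j}$ has cost at least $2^{j^{c_2}}$.
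\end{corollary}

In particular, $2d$ vertices force a cost $2^{d^{c_2}}$. A sufficiently large power of $\ln d$ in the place of $j$ already forces a superpolynomial cost, whereas the case $j=1$ is polynomial by \cite{AGR}.

\section{Approximation of Layered Bodies}

\subsection{The layers}

Fix integers $N\geq1$, $W\geq1$ and $D\geq4$. Consider the following $K=2N+8N^2$ affine functions of $\theta\in[-1,1]^N$, counted with repetitions:
\begin{equation*}
\sigma\theta_i \qquad\text{and}\qquad \sigma\theta_i+\sigma'\theta_{i'}-c,
\end{equation*}
where $1\leq i,i'\leq N$, $\sigma,\sigma'\in\{-1,1\}$ and $c\in\{1,3/2\}$. Write them as $\langle w_f,\theta\rangle-c_f$ for $f=1,\ldots,K$, and set
\begin{equation*}
\varphi_f(\theta)=(\langle w_f,\theta\rangle-c_f)_+\in[0,1],\qquad \varphi=(\varphi_1,\ldots,\varphi_K).
\end{equation*}
Define the parameters
\begin{equation}\label{param}
p=N+KD+1,\qquad L=4W,\qquad \kappa=\frac1{4p^2},\qquad \tau=\frac{\kappa}{4Lp}.
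\end{equation}

We work in the cone $E=\R^N\times\R_+^{K\times D}\times\R_+$ of $\R^p$, whose points are written $X=(x,u,z)$. We put $\bar u_f=\sum_{l=1}^Du_{f,l}$. For $a\in\{-1,1\}^N$, let
\begin{equation*}
O_a=\{X\in E:\operatorname{sign}(x)=a\},\qquad \Theta_a=\{\theta\in[-1,1]^N: a_i\theta_i\geq0,\ \forall i\}.
\end{equation*}
We also need the sets
\begin{equation*}
B=\{X\in E:\|X\|_1\leq1\},\qquad B^+=\frac{1}{1-\kappa}B,\qquad
\Gamma=\left\{X\in E:\max_{l}\min_f u_{f,l}\geq\frac z{2p}\right\}.
\end{equation*}
For $X\in O_a$ and $\gamma\in[0,1]$, let
\begin{equation}\label{defF}
\begin{split}
F(X,\gamma)=\|u\|_1+z+\max_{\theta\in\Theta_a}\Big\{&\langle\theta,x\rangle-\sum_{f=1}^K(\kappa\bar u_f-L\tau z)\varphi_f(\theta)\\
&-\tau z\max\big(\gamma,\,L(N-\|\theta\|_1)\big)\Big\}.
\end{split}
\end{equation}
This function is positively homogeneous in $X$. Finally, set
\begin{equation*}
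C_\gamma=\{X\in\Gamma:F(X,\gamma)\leq1\}.
\end{equation*}
The next lemma says that $C_\gamma$ is essentially $B$ with a thin layer on each of its $2^N$ outer facets, and that $\gamma$ controls the thickness.

\begin{lemma}\label{lem:layers}
Let $0\leq\gamma\leq\gamma'\leq1$.
\begin{enumerate}
\item[(i)] $|B^+\setminus\Gamma|\leq2^{-D}|B^+|$.
\item[(ii)] $B\cap\Gamma\subseteq C_\gamma\subseteq C_{\gamma'}\subseteq B^+$, and $|C_\gamma|\geq|B^+|/2$.
\item[(iii)] $|C_\gamma\cap O_a|=2^{-N}|C_\gamma|$ for every $a$.
\item[(iv)] $\frac{\tau}{16}(\gamma'-\gamma)|B^+|\leq|C_{\gamma'}\setminus C_\gamma|\leq(\gamma'-\gamma)|B^+|$.
\item[(v)] For rational $X$ and $\gamma$, one can decide in polynomial time whether $X\in C_\gamma$.
\end{enumerate}
\end{lemma}

\subsection{The approximating polytope}

We identify $a\in\{-1,1\}^N$ with $\omega\in\{0,1\}^N$ through $a_i=2\omega_i-1$. A function $g:\{-1,1\}^N\to[0,1]$ assigns a thickness to each layer, and so defines the set
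\begin{equation*}
C[g]=\bigcup_a\big(C_{g(a)}\cap O_a\big).
\end{equation*}
We consider maxima of quadratic polynomials:
\begin{equation}\label{maxquad}
g(a)=\max_{1\leq j\leq m}\Big(\mu_j+\sum_{i,i'}\mu_{j,i,i'}\,\omega_i\omega_{i'}\Big),\qquad |\mu_j|+\sum_{i,i'}|\mu_{j,i,i'}|\leq W,\ \forall j.
\end{equation}

\begin{theorem}\label{thm:approx}
Let $g:\{-1,1\}^N\to[0,1]$ be of the form \eqref{maxquad}. There is a polytope $Q_g\subseteq B^+\cap[-1,1]^p$, with at most $1+2N+2KD+(m+1)D$ vertices, such that
\begin{equation*}
Q_g\cap\Gamma=C[g]\qquad\text{and}\qquad |Q_g\setminus C[g]|\leq2^{1-D}\,|C[g]|.
\end{equation*}
\end{theorem}

Two features matter. First, the error is exponentially small in $D$, while the number of vertices is linear in $D$. Second, to decide whether a point of $O_a$ lies in $C[g]$, one needs the single value $g(a)$ and none of the coefficients in \eqref{maxquad}.

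\section{Discussion}

It may be surprising that uniform data hide anything about a polytope with so few vertices. The reason is that the vertices of $Q_g$ store the coefficients of $g$, while its facets display the values of $g$. The data see the facets. They could learn more in two places, and the construction deals with each of them.

The first place is the junction between two neighboring layers. Its shape could reveal how $g$ changes when one bit is flipped, which would disclose the secret $s$. The term $L(N-\|\theta\|_1)$ in \eqref{defF} does not depend on $g$, and it takes over before any bit starts to change.

The second place is near the walls $u_{f,l}=0$. The vertices that depend on $g$ have small positive $u$-coordinates, so they cannot be used freely to represent a point very close to such a wall. For $D=1$ this would affect an inverse polynomial fraction of the volume, which a polynomial sample would explore. We therefore use $D$ copies of these coordinates and of these vertices. One usable copy is enough, and all copies fail together only on an exponentially small set.

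We leave two questions open.

\paragraph{Question 1}
Is there a similar reduction for polytopes with polynomially many facets, as in \cite{GR}? Our polytopes have exponentially many facets, and the argument depends on this. They are projections of simplices, so the lower bound does cover projections of polytopes with few facets.

\paragraph{Question 2}
For which $j=j(d)$ can $\mathcal P_{d,d+j}$ be estimated in polynomial time? Under Assumption A, the threshold lies between $1$ and a power of $\ln d$. We made no attempt to optimize the exponents.

\section{Proofs}

\paragraph{Proof of Theorem \ref{thm:upper}}
Let $I=[-1,1]^d$. For every compact convex set $G\subseteq I$, the monotonicity of mixed volumes gives
\begin{equation*}
|G+H^{-1}I|-|G|\leq2^d\big((1+H^{-1})^d-1\big)\leq4^d/H.
\end{equation*}
Round the vertices of $P$ to the grid, and let $P^*$ be their convex hull. Then $|P\setminus P^*|$ and $|P^*\setminus P|$ are both at most $4^d/H\leq|P|/n^2$. With probability at least $1-1/n$, the polytope $P^*$ contains the sample. In that case $|\hat P|\leq|P^*|$, so
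\begin{equation*}
|\hat P\triangle P|=2|P\setminus\hat P|+|\hat P|-|P|\leq2|P\setminus\hat P|+|P|/n^2.
\end{equation*}
There are at most $S=(2H+1)^{dr}$ candidates. One that misses a fraction $t$ of $P$ contains the sample with probability at most $e^{-nt}$. Hence, for $x>0$,
\begin{equation*}
\PP_P\left[\hat P\neq\emptyset,\ \frac{|P\setminus\hat P|}{|P|}\geq\frac{\ln S+x}{n}\right]\leq e^{-x}.
\end{equation*}
Integrating in $x$, the risk is at most $(2\ln S+4)/n$. $\blacksquare$

\paragraph{Proof of Theorem \ref{thm:approx}}

\emph{Step 1: a convex function that encodes $g$.} For $\theta\in[-1,1]^N$, let
\begin{equation*}
\pi_{i,i'}(\theta)=2(\theta_i+\theta_{i'}-1)_+-2(\theta_i+\theta_{i'}-3/2)_+\in[0,1].
\end{equation*}
Suppose that $\theta\in\Theta_a$ and $N-\|\theta\|_1\leq1/4$. If $\omega_i=\omega_{i'}=1$, then $\theta_i+\theta_{i'}\geq3/2$. Otherwise $\theta_i+\theta_{i'}\leq1$. In both cases $\pi_{i,i'}(\theta)=\omega_i\omega_{i'}$.

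The functions $\pi_{i,i'}$ and $\|\theta\|_1=\sum_{i,\sigma}(\sigma\theta_i)_+$ are given as linear combinations of the $\varphi_f$. Replacing $\varphi_f$ by a variable $y_f$ in these combinations, we obtain affine functions $\ell_0,\ldots,\ell_m$ on $\R^K$ such that
\begin{equation*}
\ell_0(\varphi(\theta))=L(N-\|\theta\|_1),\qquad \ell_j(\varphi(\theta))=\mu_j+\sum_{i,i'}\mu_{j,i,i'}\,\pi_{i,i'}(\theta),\quad j\geq1.
\end{equation*}
We claim that
\begin{equation}\label{mask}
\max_{0\leq j\leq m}\ell_j(\varphi(\theta))=\max\big(g(a),\,L(N-\|\theta\|_1)\big),\quad\forall\theta\in\Theta_a.
\end{equation}
If $N-\|\theta\|_1\leq1/4$, this follows from $\pi_{i,i'}(\theta)=\omega_i\omega_{i'}$. Otherwise $\ell_0(\varphi(\theta))>W$, while $g(a)$ and the other $\ell_j(\varphi(\theta))$ are at most $W$. So \eqref{mask} holds again.

Now write
\begin{equation*}
\ell_j(y)-L\sum_fy_f=\beta_j-\sum_f\beta_{j,f}\,y_f,\qquad \Psi(y)=\max_{0\leq j\leq m}\Big(\beta_j-\sum_f\beta_{j,f}\,y_f\Big).
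\end{equation*}
The linear coefficients of $\ell_0$ are $0$ or $-L$. Those of the other $\ell_j$ are at most $2W=L/2$ in absolute value. Therefore
\begin{equation}\label{coef}
L/2\leq\beta_{j,f}\leq2L,\qquad \beta_j\leq LN\leq\sum_f\beta_{j,f}.
\end{equation}

\emph{Step 2: the vertices.} Let $e_i$ and $e_{f,l}$ be the basis vectors of $\R^N$ and $\R^{K\times D}$. Define $Q_g$ as the convex hull of the origin and of the points
\begin{equation*}
(\pm e_i,0,0),\qquad(0,e_{f,l},0),\qquad\frac{(\kappa w_f,e_{f,l},0)}{1+\kappa c_f},\qquad
\frac{\big(0,\ \frac\tau\kappa\sum_f\beta_{j,f}\,e_{f,l},\ 1\big)}{1-\tau\beta_j+\frac\tau\kappa\sum_f\beta_{j,f}},
\end{equation*}
for $i\leq N$, $f\leq K$, $l\leq D$ and $0\leq j\leq m$. Their number is as announced. By \eqref{coef}, all denominators are at least $1$, and all these points lie in $E\cap[-1,1]^p$.

\emph{Step 3: the gauge.} We write a generic vector of $\R^p$ as $\big(\theta,(1-\kappa y_{f,l})_{f,l},\rho\big)$, and we set $y^{(l)}=(y_{f,l})_f\in\R^K$. This vector belongs to the polar set of $Q_g$ if and only if its scalar product with each point of Step 2 is at most $1$. The four families give, in order,
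\begin{equation*}
|\theta_i|\leq1,\qquad y_{f,l}\geq0,\qquad y_{f,l}\geq\langle w_f,\theta\rangle-c_f,\qquad \rho\leq1-\tau\Psi(y^{(l)}).
\end{equation*}
Since $0\in Q_g\subseteq E$, the bipolar theorem yields $Q_g=\{X\in E:G(X)\leq1\}$, where
\begin{equation}\label{gauge}
G(X)=\|u\|_1+z+\sup\Big\{\langle\theta,x\rangle-\kappa\sum_{f,l}u_{f,l}\,y_{f,l}-\tau z\max_l\Psi(y^{(l)})\Big\}.
\end{equation}
The supremum is over $\theta\in[-1,1]^N$ and over all $y$ such that $y^{(l)}\geq\varphi(\theta)$ coordinatewise, for every $l$.

For $X\in O_a$, choose $\theta=a$ and $y^{(l)}=\varphi(a)$. By \eqref{mask}, $\Psi(\varphi(a))\leq g(a)\leq1$. Since $\tau\leq\kappa$, we get $G(X)\geq(1-\kappa)\|X\|_1$. Thus $Q_g\subseteq B^+$.

\emph{Step 4: the gauge on $\Gamma$.} Let $X\in\Gamma\cap O_a$. By \eqref{param}, there is an index $l_0$ such that
\begin{equation}\label{slack}
\kappa u_{f,l_0}\geq2L\tau z,\quad\forall f.
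\end{equation}
For any admissible pair $(\theta,y)$, the bounds \eqref{coef} give
\begin{equation*}
\max_l\Psi(y^{(l)})\geq\Psi(y^{(l_0)})\geq\Psi(\varphi(\theta))-2L\sum_f\big(y_{f,l_0}-\varphi_f(\theta)\big).
\end{equation*}
Together with \eqref{slack}, this shows that the choice $y^{(l)}=\varphi(\theta)$ for all $l$ is optimal in \eqref{gauge}. Hence
\begin{equation*}
G(X)=\|u\|_1+z+\max_{\theta\in[-1,1]^N}\big\{\langle\theta,x\rangle-\Phi(\varphi(\theta))\big\},\qquad \Phi(y)=\kappa\sum_f\bar u_fy_f+\tau z\Psi(y).
\end{equation*}
By \eqref{coef} and \eqref{slack}, $\Phi$ is nondecreasing in each coordinate.

Suppose that $a_i\theta_i<0$, and replace $\theta_i$ by $0$. The product $\langle\theta,x\rangle$ does not decrease. Each $\varphi_f$ that involves the index $i$ becomes zero, and the others are unchanged. So the maximum may be restricted to $\Theta_a$. On that set, \eqref{mask} identifies the expression with \eqref{defF}, and therefore $G(X)=F(X,g(a))$.

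This proves that $Q_g\cap\Gamma=C[g]$. By Lemma \ref{lem:layers}, $|Q_g\setminus\Gamma|\leq2^{-D}|B^+|$ and $|C[g]|\geq|B^+|/2$, which gives the bound on the volume. $\blacksquare$

\paragraph{Proof of Theorem \ref{thm:lower}}
In this proof $k$ is larger than an absolute constant. We apply Section 3 with
\begin{equation*}
N=k^2,\qquad W=4N^2,\qquad D=k,\qquad m=N+1,
\end{equation*}
and we put $R=2^{12}k/\tau$, which is an integer. Then $p=O(k^5)$, $1/\tau=O(k^{19})$ and $R=O(k^{20})$.

\emph{Step 1: the polytope attached to a secret.} Through its binary expansion, $A\in\Z_q^k$ corresponds to a vector $\omega\in\{0,1\}^N$, hence to a sign vector $a$. This correspondence is a bijection. Let
\begin{equation*}
h(t)=1-\operatorname{dist}(t,\Z)^2,\qquad g_s(a)=h\big(\langle A,s\rangle/q\big).
\end{equation*}
The function $h$ is $1$-periodic and $1$-Lipschitz, with values in $[3/4,1]$.

Let $v\in[0,1)^N$ collect the fractional parts of the numbers $2^js_i/q$, for $1\leq i\leq k$ and $0\leq j<k$. Then $\langle A,s\rangle/q=\langle v,\omega\rangle$ modulo $1$, so
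\begin{equation*}
g_s(a)=\max_{j=0,\ldots,N}\big(1-(\langle v,\omega\rangle-j)^2\big).
\end{equation*}
Expand the square and use $\omega_i=\omega_i^2$. The absolute values of the coefficients add up to at most $N^2+2N^2+N^2=W$. Theorem \ref{thm:approx} therefore provides a polytope $Q=Q_{g_s}$ with $O(k^5)$ vertices.

We combine $R$ copies of $Q$ by a join, since a Cartesian product would have too many vertices. Let $d'=d-Rp$, which is at least $R$, and let $\Delta=\{Y\in\R_+^{d'}:\|Y\|_1\leq1\}$. Define $J:\Delta\times(\R^p)^R\to\R^d$ by
\begin{equation*}
J(Y,U_1,\ldots,U_R)=(Y,Y_1U_1,\ldots,Y_RU_R).
\end{equation*}
Given a law $\nu$ on $\R^p$, let $J\nu$ be the law of $J(Y,U_1,\ldots,U_R)$ when the arguments are independent, the $U_i$ have law $\nu$, and $Y$ has density proportional to $(Y_1\cdots Y_R)^p$ on $\Delta$.

\begin{lemma}\label{lem:join}
Let $Q\subseteq[-1,1]^p$ be a polytope with $r$ vertices and $|Q|\geq1/p!$. Then $P=J(\Delta\times Q^R)$ belongs to $\mathcal P_{d,d+Rr}$. If $\nu$ is uniform on $Q$, then $J\nu$ is uniform on $P$. If $\nu$ has any density $f$, then for every Borel set $G$,
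\begin{equation*}
J\nu(G)^2\leq\frac{|G|}{|P|}\left(|Q|\int f^2\right)^R.
\end{equation*}
\end{lemma}

Here $|Q|\geq|B^+|/2\geq2^{N-1}/p!$. So $P_s=J(\Delta\times Q^R)$ belongs to $\mathcal P_{d,\,d+k^{30}}$.

\emph{Step 2: turning pairs into points.} A \emph{trial} takes a fresh pair $(A,b)$, draws $X$ uniformly in $B^+\cap O_a$, and accepts $X$ if it lies in $C_{h(b/q)}$. By Lemma \ref{lem:layers}, the acceptance probability is at least $1/2$, whatever the pair.

To produce a point $U\in\R^p$, we run $k$ trials and keep the first accepted point. If there is none, we set $U=0$. To produce a point of $\R^d$, we produce $U_1,\ldots,U_R$, draw $Y$, and apply $J$. We call this procedure the \emph{sampler}. It does not use $s$.

\begin{lemma}\label{lem:digits}
The first $T$ digits of the output of the sampler can be generated in time $(Td)^{O(1)}$, with an error of at most $2^{-k}$ in total variation.
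\end{lemma}

\emph{Step 3: the sampler under the alternative.} Fix $s$. If the errors $e$ were zero, a trial would accept $X$ exactly when $X\in C[g_s]$. Since $a$ is uniform, $X$ is uniform on $B^+$. An accepted point would thus be uniform on $C[g_s]$.

By Lemma \ref{lem:layers} (iii) and (iv), and since $h$ is $1$-Lipschitz, the error changes the outcome of a trial with probability at most
\begin{equation*}
\frac{\E|e|}q\leq\frac\alpha\pi+\frac1{2q}\leq\alpha.
\end{equation*}
All $k$ trials fail with probability at most $2^{-k}$. By Theorem \ref{thm:approx}, the uniform laws on $C[g_s]$ and on $Q$ are within $2^{1-k}$ in total variation. Add these errors over the $R$ copies, include that of Lemma \ref{lem:digits}, and use $2^{-k}\leq\alpha$. The digits of the output are then within
\begin{equation}\label{tv}
R(k+4)\alpha
\end{equation}
in total variation of those of a uniform point of $P_s$.

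\emph{Step 4: the sampler under the null hypothesis.} Let $\gamma=h(b/q)$, with $b$ uniform in $\Z_q$. An accepted point now has the law $\nu$ with density $\chi/Z$, where
\begin{equation*}
\chi(X)=\PP[X\in C_\gamma],\qquad Z=\int\chi=\E|C_\gamma|\leq|B^+|.
\end{equation*}
The digits of the output are within \eqref{tv} of those of a point with law $J\nu$. We show that $J\nu$ is spread over a much larger volume than $P_s$.

Assume that $s$ has an odd coordinate, which happens with probability $1-2^{-k}$. Then $\langle A,s\rangle$ is uniform in $\Z_q$, so $g_s(a)$ has the law of $\gamma$. By Lemma \ref{lem:layers} (iii), $|C[g_s]|=Z$. Hence $|Q|\leq(1+2^{1-k})Z$.

Each of the events $\{\gamma\geq63/64\}$ and $\{\gamma\leq55/64\}$ has probability at least $1/4$. So $1/4\leq\chi\leq3/4$ on $C_{63/64}\setminus C_{55/64}$. By Lemma \ref{lem:layers} (iv),
\begin{equation*}
Z-\int\chi^2=\int\chi(1-\chi)\geq\frac3{16}\cdot\frac{\tau}{128}|B^+|\geq2^{-10}\tau Z.
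\end{equation*}
It follows that
\begin{equation*}
|Q|\int(\chi/Z)^2\leq(1+2^{1-k})(1-2^{-10}\tau)\leq\exp(-2^{-11}\tau).
\end{equation*}
By Lemma \ref{lem:join} and the choice of $R$, we have $J\nu(G)^2\leq e^{-2k}|G|/|P_s|$. In particular,
\begin{equation}\label{spread}
|G|\leq2^k|P_s|\quad\Longrightarrow\quad J\nu(G)\leq2^{-k/2}.
\end{equation}

\emph{Step 5: the test.} The test consists of $k^2$ rounds, each with fresh pairs. A round proceeds as follows.
\begin{enumerate}
\item Feed the sampler with requested pairs to get $n$ points, and compute $\hat G$ from them.
\item In the same way, get further points $V_1,\ldots,V_{k^3}$.
\item Feed the sampler with uniform pairs, generated by the test itself, to get $V'_1,\ldots,V'_{k^3}$.
\item Compute $S=k^{-3}\sum_i\big(\mathbf 1(V_i\in\hat G)-\mathbf 1(V'_i\in\hat G)\big)$.
\end{enumerate}
If the estimator has not printed a circuit after $T$ steps, we take $\hat G=\emptyset$. The test chooses the alternative if $S>1/(2k)$ in some round. Its running time is $(Td)^{O(1)}$.

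Under the null hypothesis, the $V_i$ and the $V'_i$ have the same law and are independent of $\hat G$. By Hoeffding's inequality, the test errs with probability at most $k^2e^{-k/8}$.

Under the alternative, fix $s$ with an odd coordinate. Replace the points of items 1 and 2 by exactly uniform points of $P_s$, and those of item 3 by points with law $J\nu$. By \eqref{tv}, this changes all probabilities by at most
\begin{equation*}
k^2(n+2k^3)R(k+4)\alpha=O(nk^{26}\alpha)=O(k^{-4}).
\end{equation*}
After this replacement, the event in \eqref{weak} occurs in some round with probability at least $1-e^{-k}$. Consider the first such round. By \eqref{spread}, the conditional expectation of $S$ given $\hat G$ is at least $1/k-2^{-k/2}\geq3/(4k)$. By Hoeffding's inequality, $S>1/(2k)$ except with probability at most $e^{-k/32}$.

Both error probabilities are therefore below $1/10$ for large $k$. $\blacksquare$

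\paragraph{Proof of Corollary \ref{cor:poly}}
Suppose that the risk is at most $\varepsilon$, and let $t=(1-\varepsilon)/2$. One minus the loss lies in $[0,1]$ and has expectation at least $2t$. Hence $|\hat G\triangle P|\leq(1-t)|P|$ with probability at least $t$. On this event, $|\hat G\cap P|\geq t|P|$ and $|\hat G|\leq2|P|$. So \eqref{weak} holds on the class under consideration as soon as $k\geq1/t$.

Choose an integer $j\geq30/\min(\eta,1)$ and take $d=k^j$. Then $d\geq k^{30}$ and $\lfloor d^\eta\rfloor\geq k^{30}$, while $n$ and $T$ are polynomial in $k$. For a large constant $c$, Theorem \ref{thm:lower} solves $\LWE(k,k^{-c})$ in polynomial time. The result on $\mathrm{GapSVP}$ quoted in Section 2.2 concludes the proof. $\blacksquare$

\paragraph{Proof of Corollary \ref{cor:exp}}
Let $c_1=100/\delta$ and $k=\lfloor j^{1/30}\rfloor$. For large $d$, we have $k^{30}\leq d\leq2^{k^{\delta/2}}$, and \eqref{weak} holds as in the previous proof. Suppose that $T\leq2^{k^{\delta/2}}$. Since $n\leq T$, the value $\alpha=2^{-k^\delta}$ is allowed in Theorem \ref{thm:lower}. We obtain a circuit of size $(Td)^{O(1)}\leq2^{k^\delta}$ that solves $\LWE(k,\alpha)$, against Assumption A. Hence $T>2^{k^{\delta/2}}$, and one may take $c_2=\delta/61$. $\blacksquare$

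\section{Appendix: proofs of the lemmas}

\paragraph{Proof of Lemma \ref{lem:layers}}
Let $X$ be uniform on $B$, and let $\xi=X/\|X\|_1$. The absolute values of the coordinates of $\xi$ are distributed as $p$ independent standard exponential variables divided by their sum.

(i) The set $\Gamma$ is a cone, so its relative volume can be computed with these exponential variables. If $\zeta$ is one of them, then
\begin{equation*}
\frac{|B^+\setminus\Gamma|}{|B^+|}=\E\left[\big(1-e^{-K\zeta/(2p)}\big)^D\right]\leq D!\left(\frac K{2p}\right)^D\leq\left(\frac{KD}{2p}\right)^D\leq2^{-D}.
\end{equation*}

(ii) On $\Gamma$, the definitions \eqref{param} give
\begin{equation}\label{pos}
0\leq\kappa\bar u_f-L\tau z\leq\kappa\bar u_f,\quad\forall f.
\end{equation}
All the terms subtracted in \eqref{defF} are therefore nonnegative. This gives an upper bound on $F$, and the choice $\theta=a$ gives a lower bound:
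\begin{equation}\label{sandwich}
(1-\kappa)\|X\|_1\leq F(X,\gamma)\leq\|X\|_1,\quad\forall X\in\Gamma.
\end{equation}
Since $F$ is nonincreasing in $\gamma$, the inclusions follow. Moreover $|B\cap\Gamma|\geq(1-2^{-D})(1-\kappa)^p|B^+|\geq|B^+|/2$.

(iii) Changing the sign of $\theta_i$ permutes the functions $\varphi_f$. Change the sign of $x_i$ and apply the same permutation to the first index of $u$. This map preserves the volume and, up to a null set, it preserves $C_\gamma$. These maps act transitively on the sets $O_a$.

(iv) Let $t=\gamma'-\gamma$. For $X\in\Gamma$, we deduce from \eqref{defF} and \eqref{sandwich} that
\begin{equation*}
F(X,\gamma)\leq F(X,\gamma')+\tau zt\leq(1+2\tau t)F(X,\gamma').
\end{equation*}
Thus $C_{\gamma'}\subseteq(1+2\tau t)C_\gamma$, and $|C_{\gamma'}\setminus C_\gamma|\leq2p\tau t\,|C_{\gamma'}|\leq t|B^+|$.

For the lower bound, integration in polar coordinates gives
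\begin{equation}\label{polar}
|C_{\gamma'}\setminus C_\gamma|=|B|\ \E\left[\mathbf 1(\xi\in\Gamma)\big(F(\xi,\gamma')^{-p}-F(\xi,\gamma)^{-p}\big)\right],
\end{equation}
and the integrand is nonnegative. Write $\xi=(x,u,z)$ and consider the three conditions
\begin{equation*}
\xi\in\Gamma,\qquad\min_i|x_i|\geq2\kappa,\qquad z\geq\frac1{2p}.
\end{equation*}
The first has probability at least $15/16$. The second has probability $(1-2\kappa N)^{p-1}\geq1-N/(2p)\geq15/16$. The third has probability $(1-1/(2p))^{p-1}\geq1/2$. So they hold together with probability at least $1/4$.

Assume that they hold. By \eqref{pos}, the quantity subtracted from $\langle\theta,x\rangle$ in \eqref{defF} is Lipschitz in each $\theta_i$, with constant at most $2\kappa\|u\|_1+L\tau z\leq2\kappa\leq|x_i|$. The maximum is therefore attained at $\theta=a$, for both $\gamma$ and $\gamma'$. Hence
\begin{equation*}
F(\xi,\gamma)-F(\xi,\gamma')=\tau zt\geq\frac{\tau t}{2p}.
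\end{equation*}
Both values of $F$ are at most $1$, so the integrand in \eqref{polar} is at least $\tau t/2$. We conclude that $|C_{\gamma'}\setminus C_\gamma|\geq\tau t|B|/8\geq\tau t|B^+|/16$.

(v) Membership in $\Gamma$ is checked directly. On $\Theta_a$, the norm $\|\theta\|_1$ is linear. By \eqref{pos}, for $X\in\Gamma$ the expression maximized in \eqref{defF} is a linear function minus a nonnegative combination of maxima of two affine functions. So $F(X,\gamma)$ is the value of a linear program of polynomial size. $\square$

\paragraph{Proof of Lemma \ref{lem:join}}
Let $e_1,\ldots,e_{d'}$ be the basis of $\R^{d'}$. The set $P$ is the convex hull of the origin, of the points $(e_i,0,\ldots,0)$ with $i>R$, and of the points $(e_i,0,\ldots,v,\ldots,0)$ with $i\leq R$, where a vertex $v$ of $Q$ occupies the $i$-th block. These are $1+(d'-R)+Rr\leq d+Rr$ points of $[-1,1]^d$.

The map $J$ is injective where $Y_1\cdots Y_R\neq0$, and its Jacobian is $(Y_1\cdots Y_R)^p$. The integral of this Jacobian over $\Delta$ is $c=(p!)^R/d!$. Hence $|P|=c|Q|^R\geq1/d!$.

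If $\nu$ has density $f$, the density of $J\nu$ at the point $J(Y,U_1,\ldots,U_R)$ is $c^{-1}\prod_if(U_i)$. This proves the claim on uniform laws. The integral of the square of this density is
\begin{equation*}
\frac1c\left(\int f^2\right)^R=\frac1{|P|}\left(|Q|\int f^2\right)^R,
\end{equation*}
and the last claim follows from the Cauchy--Schwarz inequality. $\square$

\paragraph{Proof of Lemma \ref{lem:digits}}
A uniform point of $B^+\cap O_a$ is obtained from the spacings of $p$ independent uniform variables on $[0,1]$, by scaling and by imposing the signs $a$. The vector $Y$ is obtained by adding consecutive spacings of $d$ such variables. Truncate all these uniform variables to $M$ digits, and run the sampler in rational arithmetic, using Lemma \ref{lem:layers} (v). Each coordinate of $Y$ and of the proposed points moves by $O(2^{-M})$.

On each $O_a$, the function $F(\cdot,\gamma)$ is homogeneous and $2$-Lipschitz for $\|\cdot\|_1$. The outcome of a trial can therefore change in only two cases. In the first, $X$ is within $O(2^{-M})$ of one of the hyperplanes $x_i=0$ or $u_{f,l}=z/(2p)$. In the second, $|F(X,\gamma)-1|=O(p2^{-M})$. Both events have probability at most $p^{O(1)}2^{-M}$.

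Suppose that no outcome changes. Then the coordinates coming from a point $U_i=0$ are exact. For any other coordinate, the first $T$ digits can change only if it is within $O(2^{-M})$ of a multiple of $2^{-T}$. Such a coordinate equals $Y_it$, where $t$ is independent of $Y$ and is either $1$ or a coordinate of a proposed point. The variable $Y_i$ has density at most $d$, and $|t|\geq2^{-M/2}$ except with probability $d^{O(1)}2^{-M/2}$.

Altogether, the probability of a discrepancy is at most $d^{O(1)}2^{T-M/2}$. It is below $2^{-k}$ for some $M=O(T+k+\ln d)$. $\square$

\begin{thebibliography}{99}

\bibitem{AGR} J. Anderson, N. Goyal and L. Rademacher. Efficient learning of simplices. \emph{Proc. COLT}, 2013. arXiv:1211.2227.

\bibitem{BKK} C. Bhattacharyya, R. Kannan and A. Kumar. Random separating hyperplane theorem and learning polytopes. arXiv:2307.11371, 2023.

\bibitem{BLPRS} Z. Brakerski, A. Langlois, C. Peikert, O. Regev and D. Stehl\'e. Classical hardness of learning with errors. \emph{Proc. STOC}, 2013.

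\bibitem{Brunel} V.-E. Brunel. Adaptive estimation of convex sets and convex polytopes from noisy data. arXiv:1211.3224, 2012.

\bibitem{Brunel2} V.-E. Brunel. Adaptive estimation of convex and polytopal support. arXiv:1309.6602, 2013.

\bibitem{DV} A. Daniely and G. Vardi. From local pseudorandom generators to hardness of learning. \emph{Proc. COLT}, 2021.

\bibitem{FJK} A. Frieze, M. Jerrum and R. Kannan. Learning linear transformations. \emph{Proc. FOCS}, 359--368, 1996.

\bibitem{Goyal} N. Goyal. The polytope learning problem. Talk at the Simons Institute for the Theory of Computing, Berkeley, May 4, 2017.

\bibitem{GR} N. Goyal and L. Rademacher. Learning convex bodies is hard. \emph{Proc. COLT}, 2009. arXiv:0904.1227.

\bibitem{GLPR} N. Gravin, J. Lasserre, D. Pasechnik and S. Robins. The inverse moment problem for convex polytopes. \emph{Discrete Comput. Geom.} 48, 2012.

\bibitem{HILL} J. H{\aa}stad, R. Impagliazzo, L. Levin and M. Luby. A pseudorandom generator from any one-way function. \emph{SIAM J. Comput.} 28, 1999.

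\bibitem{KS} A. Klivans and A. Sherstov. Cryptographic hardness for learning intersections of halfspaces. \emph{J. Comput. System Sci.} 75, 2009.

\bibitem{KDR} G. Kur, Y. Dagan and A. Rakhlin. Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315, 2019.

\bibitem{MP} D. Micciancio and C. Peikert. Trapdoors for lattices: simpler, tighter, faster, smaller. \emph{Proc. EUROCRYPT}, 2012.

\bibitem{Packer} A. Packer. NP-hardness of largest contained and smallest containing simplices for V- and H-polytopes. \emph{Discrete Comput. Geom.} 28, 2002.

\bibitem{Peikert} C. Peikert. Public-key cryptosystems from the worst-case shortest vector problem. \emph{Proc. STOC}, 2009.

\bibitem{Regev} O. Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM} 56, 2009.

\bibitem{Tiegel} S. Tiegel. Improved hardness results for learning intersections of halfspaces. \emph{Proc. COLT}, 2024.

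\end{thebibliography}

\end{document}
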